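\documentclass[reqno]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\blam}{{\boldsymbol\lambda}}
\newcommand{\bzeta}{{\boldsymbol\zeta}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\B}{{\mathbb B}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\ep}{\varepsilon}
\newcommand{\col}{{\rm col}}
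\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Grothendieck's inequality and similarity of functional models]
{Isomorphisms of complete Pick algebras: a Grothendieck inequality and
similarity of de Branges-Rovnyak functional models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An inner row multiplier $S$ of the Arveson space $\cH(k_d)$ has a
commutative realization on the de Branges-Rovnyak space $\cH(K_S)$.
Compressing the scalar multipliers to this state space produces an
operator algebra $\cA_S$. The multiplier algebra of every complete Pick
space is of this form. We prove that every bounded algebra isomorphism
between two such algebras is implemented by a similarity of the state
spaces, with bounds that depend only on the norms of the isomorphism and
its inverse. In particular, two complete Pick spaces with the same
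multipliers differ only by multiplication by a zero-free function, and
the multiplier algebras of arbitrary varieties in the ball are classified
up to algebraic isomorphism by an equivalence of their kernels. The main
step is an extension of Bourgain's Grothendieck theorem for $H^\infty$ to
all complete Pick spaces, with a constant independent of the dimension.
\end{abstract}

\maketitle

\section{Introduction}\label{S:Intro}

Let $\B^d$ be the open unit ball of $\C^d$. We allow $d=\infty$, in which
case $\C^d$ means $\ell^2$. The Arveson (or Drury-Arveson) space
$\cH(k_d)$ is the reproducing kernel Hilbert space of the positive kernel
\begin{equation}\label{kd}
k_d(\blam,\bzeta)=\frac{1}{1-\langle\blam,\bzeta\rangle}
\qquad(\blam,\bzeta\in\B^d).
\end{equation}
We write $\cM_d$ for its algebra of scalar multipliers, $M_\phi$ for the
operator of multiplication by $\phi$, and $\|\phi\|_\cM=\|M_\phi\|$. A norm
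of a function written without a subscript is always the Hilbert space norm.

Let $\cU$ be a Hilbert space. A row multiplier $S$ from
$\cH(k_d)\otimes\cU$ to $\cH(k_d)$ is \emph{inner} if $M_S$ is a partial
isometry. The de Branges-Rovnyak space with kernel
$K_S(\blam,\bzeta)=(1-S(\blam)S(\bzeta)^*)k_d(\blam,\bzeta)$ is then
$$
\cH(K_S)=\cH(k_d)\ominus\operatorname{Ran}M_S .
$$
For finite $d$, Ball, Bolotnikov and Fang \cite{BBF} showed that $S$ has a
transfer-function realization on this space with the commuting state
operators $M_{\lambda_j}^*|_{\cH(K_S)}$. They also showed that the state
operators of every observable contractive realization of $S$ are unitarily
equivalent to these. The functional calculus of the model is the
contractive homomorphism
$$
q_S(\phi)=P_{\cH(K_S)}M_\phi|_{\cH(K_S)}\qquad(\phi\in\cM_d).
$$
We recall the Beurling-Lax theorem and the commutant lifting theorem for
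this setting.

\begin{theorem}\label{T:BL}
{\rm (See \cite{MT} for (1) and \cite{BTV} for (2).)}
\begin{enumerate}
\item A closed subspace of $\cH(k_d)$ is invariant under $M_\phi^*$ for all
$\phi\in\cM_d$ if and only if it equals $\cH(K_S)$ for some inner row
multiplier $S$.
\item If a bounded operator $a$ on $\cH(K_S)$ commutes with every
$q_S(\phi)$, then $a=q_S(\chi)$ for some $\chi\in\cM_d$ with
$\|\chi\|_\cM=\|a\|$.
\end{enumerate}
\end{theorem}

\begin{definition}
Let $S$ be an inner row multiplier with $\cH(K_S)\ne\{0\}$. The \emph{model
algebra} of $S$ is $\cA_S=q_S(\cM_d)$. It is its own commutant, and so is
closed in the weak operator topology.
\end{definition}

For $d=1$ the model algebras are $H^\infty$ and its quotients by inner
functions. For another class of examples, let $X\subset\B^d$ be nonempty,
let $\cH_X$ be the space with kernel $k_d|_{X\times X}$, and let $\cM_X$ be
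its multiplier algebra. Restriction to $X$ identifies
$$
\cN_X=\overline{\operatorname{span}}\{k_d(\cdot,\bzeta):\bzeta\in X\}
\subset\cH(k_d)
$$
with $\cH_X$. By Theorem \ref{T:BL}, $\cM_X$ is a model algebra, and each of
its elements extends to an element of $\cM_d$ of the same norm. Agler and
McCarthy \cite{AM} proved that a separable space with an irreducible
complete Nevanlinna-Pick kernel (a \emph{complete Pick space}, for short)
has a kernel of the form
\begin{equation}\label{CNP}
\gamma(x)\,k_d(b(x),b(y))\,\overline{\gamma(y)},
\end{equation}
where $\gamma$ has no zeros and $b$ is an injection into some $\B^d$ whose
range contains $0$. Thus the multiplier algebra of every complete Pick
space is a model algebra.

The isomorphism problem asks how much of the space is remembered by the
algebra; see the surveys \cite{SS,HS}. The isometric theory is well
understood \cite{DRS2,SS}, but algebraic isomorphisms have been harder to
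handle. Davidson, Ramsey and Shalit \cite{DRS2} showed that they are induced
by biholomorphisms when $d<\infty$ and the underlying sets are finite unions
of irreducible varieties and a discrete variety. On the other hand,
biholomorphic varieties can have nonisomorphic algebras \cite{DRS2,DHS}.
Isomorphic algebras are known to be similar for homogeneous varieties
\cite{DRS1,H1}, for unitarily invariant spaces \cite{H2}, and for finite
Riemann surfaces that are smoothly and transversally embedded
\cite{APV,KMS}. For finite sets of a fixed cardinality, almost isometric
isomorphisms of the spaces and of the algebras are compared in \cite{OPS}.
Each of these results uses the special geometry at hand. As far as we know,
it has remained open whether an isomorphism is always a similarity, or even
always completely bounded. We prove that it is.

\begin{theorem}\label{T:main}
There is an absolute constant $\kappa$ with the following property. Let
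$S_1$ and $S_2$ be inner row multipliers on $\B^{d_1}$ and $\B^{d_2}$, where
$1\le d_1,d_2\le\infty$, and let $\Phi\colon\cA_{S_1}\to\cA_{S_2}$ be a
bounded algebra isomorphism. Then there is an invertible operator
$T\colon\cH(K_{S_1})\to\cH(K_{S_2})$ such that
$$
\Phi(a)=TaT^{-1}\quad(a\in\cA_{S_1}),\qquad
\|T\|\le\kappa\|\Phi\|,\qquad\|T^{-1}\|\le\kappa\|\Phi^{-1}\|.
$$
In particular, $\Phi$ is weak-$*$ continuous and
$\|\Phi\|_{\rm cb}\le\kappa^2\|\Phi\|\,\|\Phi^{-1}\|$.
\end{theorem}

For multiplier algebras, boundedness of $\Phi$ is automatic. It follows that
a complete Pick space is determined by its set of multipliers, up to an
equivalent norm and multiplication by a zero-free function (Theorem
\ref{T:Pick}). It also follows that there is a necessary and sufficient
condition for isomorphism of the algebras of two arbitrary varieties
(Theorem \ref{T:var}).

A bounded isomorphism carries no evident information about matrices over
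the algebra. We recover the norms of columns by proving that every bounded
linear map $u$ from $\cM_X$ to a Hilbert space satisfies
\begin{equation}\label{GTintro}
\sum_i\|u(\phi_i)\|^2\le K_0^2\,\|u\|^2\,
\Big\|\sum_iM_{\phi_i}^*M_{\phi_i}\Big\|
\end{equation}
with an absolute constant $K_0$ (Theorem \ref{T:GT}). For $H^\infty$ this
is a theorem of Bourgain \cite{Bourgain}. We have not seen it before for
$\cM_d$ with $d\ge2$, or for the multipliers of the Dirichlet space.

Several ideas in the proof come from earlier work. Splitting a function
along the level sets of a weight by an analytic partition of unity is
Bourgain's method, developed further by Kislyakov (see \cite{GK}).
Truncating a random sum and iterating is a device used for $C^*$-algebras by
Pisier \cite{Pisier} and by Haagerup and Musat \cite{HM}. Haagerup
\cite{Haagerup} passed from a Grothendieck inequality to a similarity for
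cyclic representations of $C^*$-algebras. Fixed-point theorems have been
used to construct weights in the theory of Hardy-type spaces by Kislyakov
\cite{Kis} and Rutsky \cite{Rutsky}. The function-theoretic arguments among
these start from the modulus of a boundary function, which is not available
in a general complete Pick space. Our substitute for it is the accretive
majorant of Section \ref{S:major}.

The rest of the paper has four sections. Section \ref{S:prelim} collects
known facts about complete Pick spaces. Section \ref{S:major} constructs the
majorants, and Section \ref{S:GT} uses them to prove \eqref{GTintro}.
Section \ref{S:iso} contains the proof of Theorem \ref{T:main}, its
consequences and some examples. We make no effort to optimize constants.

\section{Complete Pick spaces and Sarason functions}\label{S:prelim}

In Sections \ref{S:prelim}--\ref{S:GT}, $X$ denotes a subset of $\B^d$
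containing $0$, and $Y$ denotes a \emph{finite} such subset. Put
$k_\bzeta=k_d(\cdot,\bzeta)$. The kernel functions are multipliers, so
$\cM_X$ is dense in $\cH_X$. Since $k_0=1$ is a unit vector,
$\|\phi\|\le\|\phi\|_\cM$. Both $\cH_Y$ and $\cM_Y$ consist of all functions
on $Y$. For a sequence of multipliers we set
$$
\|(\phi_i)\|_\col=\Big\|\sum_iM_{\phi_i}^*M_{\phi_i}\Big\|^{1/2}.
$$
An operator $A$ is \emph{accretive} if $\re A\ge0$. In that case
$(I+A)^{-1}$, $A(I+A)^{-1}$ and $(I-A)(I+A)^{-1}$ are contractions.

\begin{remark}\label{R:local}
Each of the conditions $\|f\|\le c$, $\|(\phi_i)\|_\col\le c$ and
$\re M_\phi\ge0$ says that a certain kernel is positive. Such a condition
therefore survives pointwise limits, and it holds on $X$ if and only if it
holds on every $Y\subset X$. In particular, closed balls of $\cH_X$ and
$\cM_X$ are compact for pointwise convergence. On these balls, pointwise
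convergence agrees with weak convergence and with weak operator convergence,
respectively. If a system of such conditions has a solution on every
$Y\subset X$, with norm bounds independent of $Y$, then a pointwise cluster
point of these solutions solves the system on $X$.
\end{remark}

\begin{theorem}\label{T:known}
{\rm (See Hartz \cite{H3} for (1) and Jury-Martin \cite{JM} for (2).)}
\begin{enumerate}
\item If $\phi_i\in\cM_X$ and $\|(\phi_i)\|_\col\le1$, then
$\sum_iM_{\phi_i}M_{\phi_i}^*\le I$.
\item If $f_j\in\cH_X$ and $\sum_j\|f_j\|^2\le1$, then $f_j=\phi_jf$ for
some $f\in\cH_X$ and $\phi_j\in\cM_X$ with $\|f\|\le1$ and
$\|(\phi_j)\|_\col\le1$.
\end{enumerate}
\end{theorem}

For $f\in\cH_Y$ define
$$
\sigma(f)=M_f^*f\in\cH_Y,\qquad\text{so that}\qquad
\langle g,\sigma(f)\rangle=\langle gf,f\rangle\quad(g\in\cH_Y).
$$
The function $2\sigma(f)-\|f\|^2$ is the \emph{Sarason function} of $f$. The
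next inequality is due to Aleman, Hartz, McCarthy and Richter \cite{AHMR};
see also \cite{GRS}. On a finite set it has a short proof.

\begin{lemma}\label{L:Sarason}
For every $f\in\cH_Y$ we have $M_f^*M_f\le2\re M_{\sigma(f)}$.
\end{lemma}

\begin{proof}
On the full Fock space over $\C^d$, with vacuum vector $e_0$, let
$Z_\bzeta v=\overline\bzeta\otimes v$ and $R_\bzeta=(I-Z_\bzeta)^{-1}$. Since
$Z_\blam^*Z_\bzeta=\langle\blam,\bzeta\rangle I$,
\begin{equation}\label{resolvent}
R_\blam^*R_\bzeta=k_d(\blam,\bzeta)\,(R_\blam^*+R_\bzeta-I).
\end{equation}
The formula $Jk_\bzeta=R_\bzeta e_0$ defines an isometry on $\cH_Y$, and
$Z_\blam^*Jk_\bzeta=\langle\blam,\bzeta\rangle Jk_\bzeta$. For
$f=\sum_{\bzeta\in Y}c_\bzeta k_\bzeta$ put $L_f=\sum c_\bzeta R_\bzeta$. Then
$L_f^*J=JM_f^*$, so $M_f=J^*L_fJ$. As
$\sigma(f)=\sum c_\bzeta\overline{f(\bzeta)}k_\bzeta$, identity
\eqref{resolvent} gives
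$$
L_f^*L_f=L_{\sigma(f)}^*+L_{\sigma(f)}-\|f\|^2I.
$$
Hence $M_f^*M_f\le J^*L_f^*L_fJ\le2\re M_{\sigma(f)}$.
\end{proof}

\begin{corollary}\label{C:trunc}
For $f\in\cH_Y$ and $t>0$, the function
$f^{[t]}=f\big/\big(1+\frac{\sigma(f)}{2t^2}\big)$ satisfies
$$
\|f^{[t]}\|_\cM\le t\qquad\text{and}\qquad
\|f-f^{[t]}\|\le\frac{\|\sigma(f)\|}{2t}.
$$
\end{corollary}

\begin{proof}
Let $g=\sigma(f)/(2t^2)$. Then $M_g$ is accretive, and for every $h$,
$$
\|(1+g)h\|^2\ge4\re\langle gh,h\rangle\ge t^{-2}\|fh\|^2 .
$$
This is the first estimate. The second follows from $f-f^{[t]}=f^{[t]}g$.
\end{proof}

\section{Accretive majorants}\label{S:major}

A function $f$ in the Hardy space of the disk is majorized by the analytic
function whose real part on the circle is $|f|$. In this section we find
majorants with similar properties in $\cH_Y$, with bounds that do not depend
on $Y$ or $d$. For $f,w\in\cH_Y$ we write $f\prec w$ if
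$$
|\langle fh,h\rangle|\le\re\langle wh,h\rangle
\qquad\text{for all }h\in\cH_Y.
$$

\begin{lemma}\label{L:log}
If $f\prec w$ and $\re M_w$ is invertible, then $\|f/w\|_\cM\le\pi$.
\end{lemma}

\begin{proof}
For $|z|<1$ the operator $M_{w+zf}$ has positive definite real part. Hence
$w+zf$ takes values in the open right half-plane, and
$L(z)=M_{\log(w+zf)}$ is analytic in $z$, with $L'(0)=M_{f/w}$. Von
Neumann's inequality for the half-plane gives
$\|e^{isL(z)}\|\le e^{\pi|s|/2}$ for real $s$. Differentiating
$\|e^{isL(z)}h\|^2$ at $s=0$, we get $\|L(z)-L(z)^*\|\le\pi$. For $0<r<1$,
$$
rL'(0)=\frac1{2\pi}\int_0^{2\pi}e^{-i\theta}
\big(L(re^{i\theta})-L(re^{i\theta})^*\big)\,d\theta .
$$
Thus $r\|L'(0)\|\le\pi$, and we let $r\to1$.
\end{proof}

\begin{proposition}\label{P:major}
Let $f_j\in\cH_Y$ with $\sum_j\|f_j\|^2\le1$. There is $w\in\cH_Y$ such that
$$
\|w\|\le5,\qquad\re M_w\ge I,\qquad\pm\im M_w\le4\re M_w,\qquad
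\|(f_j/w)\|_\col\le\pi .
$$
\end{proposition}

\begin{proof}
We first show that for every $g\in\cH_Y$ there is $m(g)\in\cH_Y$ with
\begin{equation}\label{modulus}
g\prec m(g)\qquad\text{and}\qquad\|m(g)\|\le2\|g\|.
\end{equation}
Let $\cC$ be the closed convex cone generated by
$\{\sigma(h):h\in\cH_Y\}$. Let $p$ be the point of $\cC$ nearest to $g$, and
put $q=p-g$. Then $\re\langle q,p\rangle=0$, and $\re\langle q,c\rangle\ge0$
for all $c\in\cC$. The operator $M_p$ is accretive by Lemma
\ref{L:Sarason}. So is $M_q$, because
$\re\langle qh,h\rangle=\re\langle q,\sigma(h)\rangle\ge0$. Therefore
$$
|\re\langle gh,h\rangle|\le\re\langle(p+q)h,h\rangle,
\qquad\|p+q\|=\|p-q\|=\|g\|.
$$
Decompose $ig=p'-q'$ in the same way. Then $m(g)=p+q+p'+q'$ satisfies
\eqref{modulus}.

By Theorem \ref{T:known}(2), it suffices to prove the proposition for a
single function $f$ with $\|f\|\le1$. Put $g_0=f$, $g_{n+1}=m(g_n)$ and
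$$
w=1+\sum_{n\ge1}4^{1-n}g_n .
$$
Since $\|g_n\|\le2^n$, we have $\|w\|\le5$. The operators $M_{g_n}$ with
$n\ge1$ are accretive, so $\re M_w\ge I$ and $f\prec w$. Lemma \ref{L:log}
gives $\|f/w\|_\cM\le\pi$. Finally,
$$
|\im\langle wh,h\rangle|\le\sum_{n\ge1}4^{1-n}\re\langle g_{n+1}h,h\rangle
\le4\re\langle wh,h\rangle ,
$$
which completes the proof.
\end{proof}

The fixed-point argument in Section \ref{S:iso} needs a convex set that
contains the reciprocals of these majorants.

\begin{definition}\label{D:B}
Let $\cB_d$ be the set of $\beta\in\cM_d$ with $\|\beta\|_\cM\le1$ for which
there is $v\in\cH(k_d)$ with $\|v\|\le85$ such that the kernel
\begin{equation}\label{Bkernel}
\begin{bmatrix}\beta(\blam)+\overline{\beta(\bzeta)}&2\\
2&v(\blam)+\overline{v(\bzeta)}\end{bmatrix}k_d(\blam,\bzeta)
\end{equation}
is positive on $\B^d\times\B^d$. We give $\cB_d$ the topology of pointwise
convergence.
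\end{definition}

\begin{theorem}\label{T:B}
The set $\cB_d$ is convex and compact. Moreover:
\begin{enumerate}
\item If $\beta\in\cB_d$, then $M_\beta$ is accretive, $\beta$ has no zeros,
and $1/\beta$ belongs to $\cH(k_d)$ with $\|1/\beta\|\le270$.
\item If $f_j\in\cH(k_d)$ and $\sum_j\|f_j\|^2\le1$, then
$\|(\beta f_j)\|_\col\le\pi$ for some $\beta\in\cB_d$.
\end{enumerate}
\end{theorem}

\begin{proof}
The pairs $(\beta,v)$ in Definition \ref{D:B} form a convex set, which is
compact by Remark \ref{R:local}. Its projection $\cB_d$ has the same
properties. By the same remark it suffices to prove (1) and (2) on each
finite set $Y$. There, positivity of \eqref{Bkernel} means that
\begin{equation}\label{block}
\begin{bmatrix}\re M_\beta&I\\ I&\re M_v\end{bmatrix}\ge0 .
\end{equation}

If \eqref{block} holds, both diagonal entries are positive definite, so
$\beta$ has no zeros. Given $h\in\cH_Y$, put $g=h/\beta$. By \eqref{block},
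$$
|\langle g,h\rangle|^2\le\re\langle\beta g,g\rangle\,\re\langle vh,h\rangle
\le|\langle g,h\rangle|\,\re\langle vh,h\rangle .
$$
Thus $1/\beta\prec v$. Lemma \ref{L:log} gives
$\|1/\beta\|\le\pi\|v\|\le270$, which proves (1).

For (2), take $w$ from Proposition \ref{P:major} and let $Q=\re M_w$. Then
$M_w=Q^{1/2}(I+iE)Q^{1/2}$ with $E=E^*$ and $\|E\|\le4$. Hence
$$
\re M_{1/w}=Q^{-1/2}(I+E^2)^{-1}Q^{-1/2}\ge(17Q)^{-1}.
$$
So $\beta=1/w$ and $v=17w$ satisfy \eqref{block}. Also $\|v\|\le85$, and
$\|\beta\|_\cM\le1$ because $Q\ge I$.
\end{proof}

\section{A Grothendieck inequality for multipliers}\label{S:GT}

Let $\Omega_n=\{1,i,-1,-i\}^n$, with coordinate functions
$\ep_1,\dots,\ep_n$, and let $\E$ denote the average over $\Omega_n$. A
random combination of the entries of a contractive column can have large
multiplier norm. We show that it is nevertheless close to a random
multiplier whose norm is bounded by a constant.

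\begin{proposition}\label{P:split}
Let $\phi_1,\dots,\phi_n\in\cM_X$ with $\|(\phi_i)\|_\col\le1$, and put
$F=\sum_i\ep_i\phi_i$. For each $t>0$ there are functions
$G,R\colon\Omega_n\to\cM_X$ such that
$$
F=G+R,\qquad\max_{\Omega_n}\|G\|_\cM\le70t,\qquad
\E\,M_R^*M_R\le(200/t)^2I .
$$
\end{proposition}

\begin{proof}
By Remark \ref{R:local} we may assume that $X=Y$ is finite.

\emph{Step 1: a fourth moment.} The average of
$\overline{\ep_a}\ep_b\overline{\ep_c}\ep_e$ vanishes unless $(a,c)=(b,e)$ or
$(a,c)=(e,b)$. By Theorem \ref{T:known}(1),
\begin{equation}\label{fourth}
\E(M_F^*M_F)^2\le\Big(\sum_iM_{\phi_i}^*M_{\phi_i}\Big)^2+
\sum_iM_{\phi_i}^*\Big(\sum_jM_{\phi_j}M_{\phi_j}^*\Big)M_{\phi_i}\le2I .
\end{equation}
For a fixed function $\theta$ on $Y$ we have
$\sigma(\theta F)=M_\theta^*M_F^*M_F\theta$. Corollary \ref{C:trunc} and
\eqref{fourth} give
\begin{equation}\label{error}
\E\|\theta F-(\theta F)^{[t]}\|^2\le
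\frac{\|\theta\|_\cM^2\,\|\theta\|^2}{2t^2}.
\end{equation}

\emph{Step 2: a partition of unity.} Fix $w\in\cH_Y$ with $\re M_w\ge I$ and
set
$$
\psi_s=\frac{sw}{(1+sw)^2}
=\frac14\Big(1-\Big(\frac{1-sw}{1+sw}\Big)^2\Big)\qquad(s>0).
$$
Then $\|\psi_s\|_\cM\le1/2$, and $sw\psi_s$ and $(1+sw)^{-2}$ are contractive
multipliers. Since $\int_0^\infty s^3(1+s)^{-8}\,ds=1/140$, analytic
continuation to the right half-plane gives
\begin{equation}\label{unity}
140\int_0^\infty\psi_s^4\,\frac{ds}s=1\quad\text{on }Y.
\end{equation}
We also have, for all $h\in\cH_Y$,
\begin{equation}\label{square}
\int_0^\infty\|M_{\psi_s}h\|^2\,\frac{ds}s\le\frac12\|h\|^2,\qquad
\int_0^\infty\|M_{\psi_s}^*h\|^2\,\frac{ds}s\le\frac12\|h\|^2 .
\end{equation}
Indeed, let $A$ be $M_w$ or $M_w^*$, and put $h_s=(I+sA)^{-2}h$. Since $A$ is
accretive,
$$
-s\frac d{ds}\|(I+sA)^{-1}h\|^2=2\re\langle sAh_s,h_s+sAh_s\rangle
\ge2\|sAh_s\|^2,
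$$
and integration gives \eqref{square}.

\emph{Step 3: the estimate for one weight.} Put $g_s=(\psi_s^2F)^{[t]}$ and
$r_s=\psi_s^2F-g_s$, and define
$$
G=140\int_0^\infty\psi_s^2g_s\,\frac{ds}s,\qquad
R=140\int_0^\infty\psi_s^2r_s\,\frac{ds}s .
$$
The integrals converge absolutely, since $\psi_s=O(\min(s,1/s))$ on the
finite set $Y$. By \eqref{unity}, $F=G+R$. By \eqref{square} and the bound
$\|g_s\|_\cM\le t$,
$$
|\langle Gh,h'\rangle|\le140\,t\int_0^\infty\|M_{\psi_s}h\|\,
\|M_{\psi_s}^*h'\|\,\frac{ds}s\le70t\,\|h\|\,\|h'\| .
$$
Next, $w\psi_s^2r_s=\psi_s\cdot(sw\psi_s)\cdot s^{-1}r_s$. The second
inequality in \eqref{square} therefore gives, by duality,
$$
\|Rw\|^2\le\frac{140^2}2\int_0^\infty s^{-2}\|r_s\|^2\,\frac{ds}s .
$$
By \eqref{error} with $\theta=\psi_s^2$ we have
$\E\|r_s\|^2\le\|\psi_s^2\|^2/(32t^2)$. Also
$s^{-1}\psi_s^2=(1+sw)^{-2}\psi_sw$, so $s^{-1}\|\psi_s^2\|\le\|\psi_sw\|$.
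The first inequality in \eqref{square} now yields
\begin{equation}\label{oneweight}
\E\|Rw\|^2\le\frac{140^2}{128\,t^2}\,\|w\|^2 .
\end{equation}

\emph{Step 4: all weights at once.} Let $\rho$ be a density matrix on
$\cH_Y$, that is, a positive operator of trace one. Write
$\rho=\sum_j\langle\cdot,f_j\rangle f_j$, so that $\sum_j\|f_j\|^2=1$. Choose
$w$ by Proposition \ref{P:major}, and let $G$ and $R$ be as in Step 3. By
\eqref{oneweight},
$$
\tr\big(\rho\,\E M_R^*M_R\big)=\E\sum_j\|Rf_j\|^2\le\pi^2\,\E\|Rw\|^2
\le\frac{25\pi^2\,140^2}{128\,t^2}\le\Big(\frac{200}t\Big)^2 .
$$
The function $\tr(\rho\,\E M_{F-G}^*M_{F-G})$ is continuous, affine in $\rho$
and convex in $G$. The density matrices, and the functions $G$ with
$\max\|G\|_\cM\le70t$, form compact convex subsets of finite-dimensional
spaces. By the minimax theorem, a single $G$ works for all $\rho$.
\end{proof}

\begin{theorem}\label{T:GT}
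Let $K_0=56000$ and let $\phi_1,\dots,\phi_n\in\cM_X$.
\begin{enumerate}
\item There is a function $G\colon\Omega_n\to\cM_X$ such that
$$
\E\,\overline{\ep_i}G=\phi_i\quad(1\le i\le n),\qquad
\max_{\Omega_n}\|G\|_\cM\le K_0\|(\phi_i)\|_\col .
$$
\item Every bounded linear map $u$ from $\cM_X$ to a Hilbert space satisfies
$$
\sum_i\|u(\phi_i)\|^2\le K_0^2\,\|u\|^2\,\|(\phi_i)\|_\col^2 .
$$
\end{enumerate}
\end{theorem}

\begin{proof}
Assume that $\|(\phi_i)\|_\col=1$. Proposition \ref{P:split} with $t=400$
gives $F=G_0+R$ with $\max\|G_0\|_\cM\le K_0/2$. Put
$\phi_i'=\E\,\overline{\ep_i}R$, so that
$\phi_i=\E\,\overline{\ep_i}G_0+\phi_i'$. By Bessel's inequality,
$$
\sum_i\|\phi_i'h\|^2\le\E\|Rh\|^2\le\tfrac14\|h\|^2\qquad(h\in\cH_X).
$$
Thus $\|(\phi_i')\|_\col\le1/2$, and we may repeat the construction with
$(\phi_i')$. This produces $G_0,G_1,\dots$ with
$\max\|G_m\|_\cM\le2^{-m-1}K_0$, and their sum satisfies (1). Part (2)
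follows because $\sum_i\|u(\phi_i)\|^2\le\E\|u(G)\|^2$, again by Bessel's
inequality.
\end{proof}

The next corollary is not needed for Theorem \ref{T:main}. It extends two
other results of Bourgain on $H^\infty$ and the disk algebra.

\begin{corollary}\label{C:cotype}
\begin{enumerate}
\item The dual of $\cM_X$ has cotype $2$. More precisely,
$(\sum_i\|\ell_i\|^2)^{1/2}\le K_0\,\E\|\sum_i\ep_i\ell_i\|$ for all
$\ell_1,\dots,\ell_n\in\cM_X^*$.
\item Let $d<\infty$, and let $u$ be a bilinear form on the polynomials such
that $|u(p,q)|\le\|p\|_\cM\|q\|_\cM$, the norms being those of $\cM_d$. Then
$$
\Big|\sum_iu(p_i,q_i)\Big|\le3K_0^2\,\|(p_i)\|_\col\,\|(q_i)\|_\col .
$$
\end{enumerate}
\end{corollary}

\begin{proof}
If $\sum\|\phi_i\|_\cM^2\le1$, take $G$ from Theorem \ref{T:GT}(1). Then
$\sum\ell_i(\phi_i)=\E(\sum\overline{\ep_i}\ell_i)(G)$, and (1) follows by
taking the supremum over $(\phi_i)$.

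For (2), let $\Pi_N\phi$ be the $N$th Fej\'er mean of the homogeneous
expansion of $\phi$. The form $u_N(\phi,\chi)=u(\Pi_N\phi,\Pi_N\chi)$ has
norm at most one on $\cM_d\times\cM_d$. Let $c_N$ be the best constant in
the asserted inequality for $u_N$. It is finite, because
$\|\Pi_N\phi\|_\cM$ is bounded by a multiple of $\|\phi\|$. Given contractive
columns $(\phi_i)$ and $(\chi_i)$, use Proposition \ref{P:split} with
$t=800$ to write $F=\sum\ep_i\phi_i=G+R$ and
$F'=\sum\overline{\ep_i}\chi_i=G'+R'$. Then
$$
\sum_iu_N(\phi_i,\chi_i)
=\E\big[u_N(G,G')+u_N(R,F')+u_N(F,R')-u_N(R,R')\big].
$$
Hence $c_N\le K_0^2+\frac9{16}c_N$, so $c_N\le3K_0^2$. Now let $N\to\infty$.
\end{proof}

Call a functional on $\cM_d$ \emph{normal} if it is a norm limit of finite
linear combinations of point evaluations. A normal functional is continuous
on bounded sets for pointwise convergence. We shall use Theorem \ref{T:GT}
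in the following form.

\begin{theorem}\label{T:factor}
Let $u$ be a bounded linear map from $\cM_d$ to a Hilbert space $\cK$, and
suppose that $\langle u(\cdot),\eta\rangle$ is normal for every
$\eta\in\cK$. Then there is $\beta\in\cB_d$ such that
$$
\|u(\beta\phi)\|\le\pi K_0\,\|u\|\,\|\phi\|\qquad(\phi\in\cM_d).
$$
\end{theorem}

\begin{proof}
Suppose first that $u(\phi)$ depends only on the restriction of $\phi$ to a
finite set $Y$. Multipliers extend from $Y$ with the same norm, so $u$
induces a map on $\cM_Y$ of norm $\|u\|$. Let $c=K_0\|u\|$. Given
$\phi_1,\dots,\phi_n\in\cM_Y$ and $a_i\ge0$ with $\sum a_i=1$, Theorem
\ref{T:GT}(2) provides a density matrix $\rho$ on $\cH_Y$ with
$$
\sum_ia_i\big(c^2\tr(\rho M_{\phi_i}^*M_{\phi_i})-\|u(\phi_i)\|^2\big)\ge0 .
$$
By the minimax theorem, some $\rho$ makes each of the $n$ expressions in
parentheses nonnegative. By compactness, one $\rho$ does so for all
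$\phi\in\cM_Y$. Write $\rho=\sum_j\langle\cdot,f_j\rangle f_j$, and extend
each $f_j$ to an element of $\cH(k_d)$ of the same norm. Then
$\|u(\phi)\|^2\le c^2\sum_j\|\phi f_j\|^2$ for $\phi\in\cM_d$, and Theorem
\ref{T:B}(2) gives the required $\beta$.

In general, let $P$ be an orthogonal projection of finite rank on $\cK$, and
let $\tau>0$. By normality, $Pu$ is within $\tau$ in norm of a map of the
kind just treated. So the set of $\beta\in\cB_d$ that satisfy
$$
\|Pu(\beta\phi)\|\le\pi K_0(\|u\|+\tau)\|\phi\|+\tau\|\phi\|_\cM
\qquad(\phi\in\cM_d)
$$
is nonempty. It is closed, again by normality. These sets decrease as $P$
increases and $\tau$ decreases. They have a common point by compactness of
$\cB_d$, and this point is the required $\beta$.
\end{proof}

\section{Isomorphisms of model algebras}\label{S:iso}

Let $\Phi$ be as in Theorem \ref{T:main}. For $j=1,2$ we write
$\cN_j=\cH(K_{S_j})$ and $q_j=q_{S_j}$, and we let $P_j$ be the orthogonal
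projection of $\cH(k_{d_j})$ onto $\cN_j$. Then
\begin{equation}\label{module}
q_j(\phi)P_jf=P_j(\phi f)\qquad(\phi\in\cM_{d_j},\ f\in\cH(k_{d_j})).
\end{equation}
In particular $P_j1$ is a cyclic vector for $\cA_{S_j}$. The maps
$$
\Theta_1=\Phi\circ q_1\colon\cM_{d_1}\to\cA_{S_2},\qquad
\Theta_2=\Phi^{-1}\circ q_2\colon\cM_{d_2}\to\cA_{S_1}
$$
are bounded unital homomorphisms. For $\beta\in\cB_d$ and $t>0$, Theorem
\ref{T:B}(1) shows that $1/(t+\beta)$ is a multiplier, and that
\begin{equation}\label{approxid}
\Big\|\frac\beta{t+\beta}\Big\|_\cM\le1,\qquad
\frac\beta{t+\beta}\to1\ \text{ pointwise as }t\to0 .
\end{equation}

\begin{proposition}\label{P:normal}
For all $\xi,\eta\in\cN_2$, the functional
$\langle\Theta_1(\cdot)\xi,\eta\rangle$ is normal. The same holds for
$\Theta_2$ and vectors in $\cN_1$.
\end{proposition}

\begin{proof}
We first show that $\Theta_1(\beta)$ has dense range for every
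$\beta\in\cB_{d_1}$. Put $e_t=t/(t+\beta)$, so that $\|e_t\|_\cM\le1$ and
$\|e_t\beta\|_\cM\le t$. Let $e\in\cA_{S_2}$ be a weak operator cluster point
of $\Theta_1(e_t)$ as $t\to0$. Then $e\,\Theta_1(\beta)=0$, and hence
$\Phi^{-1}(e)q_1(\beta)=0$. By \eqref{approxid}, $q_1(\beta)$ has dense range.
So $e=0$. The identity is therefore a weak operator cluster point of
$$
I-\Theta_1(e_t)=\Theta_1(\beta)\,\Theta_1\big(1/(t+\beta)\big),
$$
and the range of $\Theta_1(\beta)$ is dense.

Now fix unit vectors $\xi,\eta\in\cN_2$ and $\tau>0$. We claim that there is
$r>0$ such that
\begin{equation}\label{small}
\|\phi\|_\cM\le1,\ \ \|\phi\|\le r\quad\Longrightarrow\quad
\|\Theta_1(\phi)\xi\|\le\tau .
\end{equation}
If not, there are $\phi_n$ with $\|\phi_n\|_\cM\le1$, $\|\phi_n\|\le4^{-n}$
and $\|\Theta_1(\phi_n)\xi\|>\tau$. Theorem \ref{T:B}(2), applied to the
functions $2^n\phi_n$, gives $\beta\in\cB_{d_1}$ with
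$\|\beta\phi_n\|_\cM\le2^{-n}\pi$. The bounded sequence $\Theta_1(\phi_n)$
then tends to zero on the dense range of $\Theta_1(\beta)$. Hence it tends
to zero strongly, which is a contradiction.

By \eqref{small} and homogeneity,
$$
|\langle\Theta_1(\phi)\xi,\eta\rangle|\le\tau\|\phi\|_\cM+(\tau/r)\|\phi\|
\qquad(\phi\in\cM_{d_1}).
$$
By the Hahn-Banach theorem, our functional is the sum of a functional of
norm at most $\tau$ and one of the form $\langle\cdot,g\rangle$ with
$g\in\cH(k_{d_1})$. The latter is normal, because $g$ is a limit of linear
combinations of kernel functions. Since $\tau$ was arbitrary, the assertion
about $\Theta_1$ follows. The proof for $\Theta_2$ is the same.
\end{proof}

Theorem \ref{T:factor} now lets us control any vector of one module by a
cyclic vector of the other. We look for two cyclic vectors that control each
other.

\begin{proof}[Proof of Theorem \ref{T:main}]
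Put $\kappa=270\pi K_0$. Let $\cR_1$ be the set of pairs
$(\beta_1,\beta_2)\in\cB_{d_1}\times\cB_{d_2}$ such that
\begin{equation}\label{R1}
\|\Theta_1(\beta_1\phi)P_2(1/\beta_2)\|\le\kappa\|\Phi\|\,\|\phi\|
\qquad(\phi\in\cM_{d_1}).
\end{equation}
Let $\cR_2$ be the set of pairs such that
\begin{equation}\label{R2}
\|\Theta_2(\beta_2\phi)P_1(1/\beta_1)\|\le\kappa\|\Phi^{-1}\|\,\|\phi\|
\qquad(\phi\in\cM_{d_2}).
\end{equation}

\emph{Step 1: the sections are nonempty and convex.} Fix $\beta_2$. The map
$u(\phi)=\Theta_1(\phi)P_2(1/\beta_2)$ has norm at most $270\|\Phi\|$. By
Proposition \ref{P:normal} and Theorem \ref{T:factor}, some $\beta_1$
satisfies \eqref{R1}. The set of such $\beta_1$ is convex, because the left
side of \eqref{R1} is a seminorm in $\beta_1$. Likewise, for fixed $\beta_1$,
the set of $\beta_2$ satisfying \eqref{R2} is nonempty and convex.

\emph{Step 2: $\cR_1$ and $\cR_2$ are closed.} Let a net
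$(\beta_1^\alpha,\beta_2^\alpha)$ in $\cR_1$ converge to $(\beta_1,\beta_2)$,
and fix $\phi\in\cM_{d_1}$. By Theorem \ref{T:BL}(2) there is a bounded net
$\chi^\alpha$ in $\cM_{d_2}$ with
$q_2(\chi^\alpha)=\Theta_1(\beta_1^\alpha\phi)$. After passing to a subnet,
$\chi^\alpha$ converges pointwise to some $\chi\in\cM_{d_2}$. Taking weak
operator limits and using Proposition \ref{P:normal}, we get
$q_2(\chi)=\Theta_1(\beta_1\phi)$. The net $\chi^\alpha/\beta_2^\alpha$ is
bounded in $\cH(k_{d_2})$ and converges pointwise, hence weakly, to
$\chi/\beta_2$. By \eqref{module},
$$
\Theta_1(\beta_1^\alpha\phi)P_2(1/\beta_2^\alpha)
=P_2(\chi^\alpha/\beta_2^\alpha)\longrightarrow
P_2(\chi/\beta_2)=\Theta_1(\beta_1\phi)P_2(1/\beta_2)
$$
weakly. So \eqref{R1} holds in the limit. The same argument applies to
$\cR_2$.

\emph{Step 3: $\cR_1$ meets $\cR_2$.} Consider the set-valued map
$$
(\beta_1,\beta_2)\longmapsto\{(\gamma_1,\gamma_2):
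(\gamma_1,\beta_2)\in\cR_1,\ (\beta_1,\gamma_2)\in\cR_2\}
$$
of $\cB_{d_1}\times\cB_{d_2}$ into itself. By Steps 1 and 2 it has nonempty
convex values and a closed graph. By Theorem \ref{T:B} its domain is a
nonempty compact convex subset of a locally convex Hausdorff space. The
Kakutani-Fan-Glicksberg theorem \cite{Fan,Glicksberg} asserts that, under
these hypotheses, some point belongs to its own image. Such a point
$(\beta_1,\beta_2)$ lies in $\cR_1\cap\cR_2$.

\emph{Step 4: the similarity.} Put $\xi_j=P_j(1/\beta_j)$. Since
$q_j(\beta_j)\xi_j=P_j1$, the vector $\xi_j$ is cyclic for $\cA_{S_j}$. By
\eqref{R1}, the map $\phi\mapsto\Theta_1(\beta_1\phi)\xi_2$ extends to an
operator from $\cH(k_{d_1})$ to $\cN_2$ of norm at most $\kappa\|\Phi\|$.
This operator annihilates every product of a multiplier with an entry of the
row $S_1$, because $q_1$ does. These products span a dense subspace of
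$\operatorname{Ran}M_{S_1}=\cN_1^\perp$. Hence there is an operator
$T\colon\cN_1\to\cN_2$ with $\|T\|\le\kappa\|\Phi\|$ and
\begin{equation}\label{defT}
TP_1\phi=\Theta_1(\beta_1\phi)\xi_2\qquad(\phi\in\cM_{d_1}).
\end{equation}
By \eqref{module} and \eqref{defT}, $Ta=\Phi(a)T$ for all $a\in\cA_{S_1}$.

Take $\phi=1/(t+\beta_1)$ in \eqref{defT} and let $t\to0$. By
\eqref{approxid}, $\phi\to1/\beta_1$ weakly. By \eqref{approxid} and
Proposition \ref{P:normal}, $\Theta_1(\beta_1\phi)\to I$ in the weak operator
topology. Thus $T\xi_1=\xi_2$.

In the same way, \eqref{R2} gives $T'\colon\cN_2\to\cN_1$ with
$\|T'\|\le\kappa\|\Phi^{-1}\|$, $T'\Phi(a)=aT'$ and $T'\xi_2=\xi_1$. The
operator $T'T$ commutes with $\cA_{S_1}$ and fixes the cyclic vector $\xi_1$,
so $T'T=I$. Similarly $TT'=I$. This completes the proof.
\end{proof}

\subsection{The isomorphism problem for complete Pick spaces}

We now specialize to algebras of functions, where no continuity assumption
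is needed.

\begin{theorem}\label{T:Pick}
Let $\cH_1$ and $\cH_2$ be complete Pick spaces.
\begin{enumerate}
\item Every algebra isomorphism between their multiplier algebras is
implemented by an invertible operator from $\cH_1$ onto $\cH_2$.
\item Suppose that $\cH_1$ and $\cH_2$ are spaces of functions on the same
set. They have the same multipliers if and only if $\cH_2=\delta\,\cH_1$,
with equivalent norms, for some function $\delta$ without zeros.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\Phi$ be an algebra isomorphism. For each point $x$, the map
$\phi\mapsto\Phi(\phi)(x)$ is a character of a Banach algebra, so it is
continuous. The closed graph theorem shows that $\Phi$ is bounded. Now (1)
follows from \eqref{CNP} and Theorem \ref{T:main}.

If the multipliers are the same, (1) gives an invertible $T$ with
$T(\phi f)=\phi\,Tf$. Let $\gamma\in\cH_1$ be the function in \eqref{CNP},
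and put $\delta=(T\gamma)/\gamma$. The functions $\phi\gamma$ are dense in
$\cH_1$, so $Tf=\delta f$ for all $f$. Since $T$ is onto, $\delta$ has no
zeros. The converse is immediate.
\end{proof}

For instance, a complete Pick space on the disk whose multiplier algebra is
$H^\infty$ must be $\delta H^2$ with an equivalent norm. The Dirichlet space
and $\cH(k_d)$ are determined by their multipliers in the same sense.

As in \cite{DRS2}, a \emph{variety} is a nonempty set $V\subset\B^d$ that is
the common zero set of a family of functions in $\cH(k_d)$. Equivalently,
$k_\blam\in\cN_V$ only when $\blam\in V$.

\begin{theorem}\label{T:var}
Let $V\subset\B^{d}$ and $W\subset\B^{d'}$ be varieties, where
$d,d'\le\infty$. The following are equivalent:
\begin{enumerate}
\item $\cM_V$ and $\cM_W$ are isomorphic as algebras.
\item $\cM_V$ and $\cM_W$ are similar.
\item There are a bijection $F\colon W\to V$, a function $\delta$ on $W$ and
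a constant $C$ such that, in the order of positive kernels on $W$,
$$
C^{-1}k_{d'}(\blam,\bzeta)\le
\delta(\blam)\,k_d(F(\blam),F(\bzeta))\,\overline{\delta(\bzeta)}
\le C\,k_{d'}(\blam,\bzeta).
$$
\end{enumerate}
Every algebra isomorphism from $\cM_V$ onto $\cM_W$ has the form
$\phi\mapsto\phi\circ F$ with $F$ as in {\rm (3)}.
\end{theorem}

\begin{proof}
The implication (1)$\Rightarrow$(2) is proved as in Theorem
\ref{T:Pick}(1). Suppose that $T\colon\cN_V\to\cN_W$ implements an
isomorphism. Then $T^*$ maps the joint eigenvectors of the adjoint
multiplication operators in $\cN_W$ onto those in $\cN_V$. Comparing Taylor
coefficients shows that a joint eigenvector of the operators
$M_{\lambda_j}^*$ in $\cH(k_d)$ is a multiple of a kernel function. Since $V$
and $W$ are varieties,
$$
T^*k_\blam=\overline{\delta(\blam)}\,k_{F(\blam)}\qquad(\blam\in W)
$$
for a bijection $F\colon W\to V$ and a function $\delta$. The inequalities
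in (3) say exactly that the map defined by this formula is bounded and
bounded below. Moreover $Tf=\delta\cdot(f\circ F)$ on $W$, so the isomorphism
is composition with $F$. Conversely, if (3) holds, the same formula defines
an invertible operator, which implements composition with $F$. Thus
(3)$\Rightarrow$(1).
\end{proof}

\subsection{Examples}

Three examples show the role of the hypotheses and of the factor $\delta$.

\begin{example}
The factor $\delta$ cannot be omitted, even when both kernels are normalized
at the same point. The sets $V=\{1-2^{-n}\}_{n\ge0}$ and
$W=\{1-4^{-n}\}_{n\ge0}$ are interpolating sequences in the disk, so
$\cM_V$ and $\cM_W$ both equal $\ell^\infty$. The order-preserving bijection
$F\colon W\to V$ fixes $0$ and induces an isomorphism. On the diagonal,
Theorem \ref{T:var}(3) forces $|\delta(1-4^{-n})|^2$ to be comparable to
$2^n$.
\end{example}

\begin{example}
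In Theorem \ref{T:Pick}, it is not enough that one of the two spaces be a
complete Pick space. The Hardy and Bergman spaces of the disk have the same
multipliers. The powers of the shift are isometries on the first space and
tend strongly to zero on the second, so the two shifts are not similar.
\end{example}

\begin{example}
For model algebras that are not semisimple, boundedness of $\Phi$ must be
assumed. Let $d=\infty$, and let $\cH(K_S)$ be the closed span of
$1,\lambda_1,\lambda_2,\dots$. Then $\cA_S=\C\oplus\ell^2$, with zero
multiplication on $\ell^2$. Every linear bijection of $\ell^2$, bounded or
not, induces an automorphism of $\cA_S$.
\end{example}

\end{document}
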